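\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\parskip \medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathfrak{F}}
\def\W{\mathfrak{W}}
\def\T{\mathfrak{T}}
\def\HH{\mathcal{H}}
\def\en{\mathcal{E}}
\def\la{\lambda}
\def\br{\mathrm{br}}
\def\con{\leftrightarrow}

\begin{document}
\title{Determinantal processes and the trees of the free spanning forest: the nonunimodular case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an infinite network $G$, consider the free and the wired uniform spanning forests, which are determinantal processes on the edges of $G$. Benjamini, Lyons, Peres and Schramm asked whether, for transitive $G$, every free tree has infinitely many ends as soon as the two forests differ, and whether the number of free trees is always one or infinity. The answers were known for unimodular $G$. We answer both questions in the affirmative for all transitive networks. When the forests differ, we show that all free trees have the same branching number, that this number exceeds $1$, and hence that the trees are transient. The lower bound requires no symmetry: it holds on every network of bounded geometry on which the two forests are ``uniformly distinct''. Its proof replaces mass transport by a comparison of Gram determinants.
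\end{abstract}

\section{Introduction}

A \emph{network} $G=(V,E,c)$ is an infinite, connected, locally finite simple graph with a conductance $c(e)>0$ on each edge. It carries two canonical random spanning forests, the free forest $\F$ and the wired forest $\W$ (see Section \ref{defs} for the definitions). The network is \emph{transitive} if its conductance-preserving automorphisms act transitively on $V$. The \emph{ends} of a tree are the infinite self-avoiding paths issuing from a fixed vertex.

Benjamini, Lyons, Peres and Schramm posed the following questions (\cite{BLPS}, Questions 15.8 and 15.6):

\begin{question}
\label{qends}
If $G$ is transitive and the laws of $\F$ and $\W$ differ, does every tree of $\F$ have infinitely many ends a.s.?
\end{question}

\begin{question}
\label{qnum}
If $G$ is transitive, is the number of trees of $\F$ a.s.\ either $1$ or $\infty$?
\end{question}

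We settle both. The first answer is stated in terms of the branching number $\br(T)$ of a tree $T$, which is the reciprocal of its critical percolation probability.

\begin{theorem}
\label{ends}
Let $G$ be a transitive network on which the laws of $\F$ and $\W$ differ. Then there is a constant $\beta>1$ such that a.s.\ every tree of $\F$ has branching number $\beta$. In particular, a.s.\ every tree of $\F$ is transient and has uncountably many ends.
\end{theorem}

\begin{theorem}
\label{number}
On a transitive network, either $\F$ is a.s.\ connected or $\F$ a.s.\ has infinitely many trees.
\end{theorem}

The closest earlier results are those of Hutchcroft and Nachmias \cite{HN} and of Tim\'ar \cite{Ti}. These works answer Questions \ref{qends} and \ref{qnum} for \emph{unimodular} networks, a class which contains all Cayley graphs, and they give transience in that case as well. They rest on the mass transport principle and on indistinguishability of the trees. Without unimodularity the principle holds only in a weighted form, and indistinguishability can fail.

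On nonunimodular networks, as far as we know, only particular families had been treated. Tang \cite{Ta} analysed grandparent graphs and certain products. Pete and Tim\'ar \cite{PT} found a nonunimodular graph on which the forests differ and yet some free trees have finite total Haar weight. For the weighted transport principle such a tree behaves like a finite cluster, and Theorem \ref{ends} shows that it nevertheless branches at an exponential rate. Recently Li and Yu \cite{LY} proved a zero-one law which implies that the number of trees of $\F$, and the total number of their excessive ends, are a.s.\ constant on every network. Our theorems concern the value of the first constant and the ends of each individual tree.

The main part of Theorem \ref{ends} is a case of a statement in which no group appears. For an edge $e$, put
\[ \delta(e)=\P(e\in\F)-\P(e\in\W). \]
This is non-negative, and the two forests have the same law exactly when $\delta\equiv0$. We say that $G$ has \emph{bounded geometry} if its degrees are bounded and its conductances lie in an interval $[c_-,c_+]\subset(0,\infty)$. The ball of radius $r$ about $x$ in the graph metric is denoted by $B(x,r)$.

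\begin{definition}
\label{unif}
The forests of $G$ are \emph{uniformly distinct} if there are $r<\infty$ and $\delta_0>0$ such that every ball $B(x,r)$ contains both endpoints of some edge $e$ with $\delta(e)\ge\delta_0$.
\end{definition}

\begin{theorem}
\label{main}
Let $G$ be a network of bounded geometry whose forests are uniformly distinct. Then a.s.\ every tree $T$ of $\F$ satisfies $\br(T)\ge\beta_0$, where $\beta_0>1$ depends only on $r$, $\delta_0$, $c_\pm$ and the maximal degree. If $\delta(e)\ge\delta_0$ for all edges $e$, one can take $\beta_0=1/(1-\delta_0)$.
\end{theorem}

Some uniformity is needed. On two copies of $\Z^3$ joined by an edge the forests differ, but $\F$ is a single tree with two ends. For the wired forest, the corresponding passage from symmetry to a uniform geometric hypothesis was made by Lyons, Morris and Schramm \cite{LMS}, the conclusion there being that every tree has one end.

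Theorem \ref{main} also applies to bounded distortions of transitive networks, for instance to every graph of bounded degree that is roughly isometric to the hyperbolic plane.

\begin{corollary}
\label{rough}
Let $G$ have bounded geometry and be roughly isometric to a transitive network on which the two forests differ. Then a.s.\ the branching numbers of the trees of the free forest of $G$ are bounded away from $1$.
\end{corollary}

Our approach comes from the completeness problem for determinantal processes. The complement of $\W$ is the determinantal process attached to the Hilbert space of sourceless flows of finite energy. Its completeness means that no such flow, other than $0$, is supported on $\W$. This is the form in which Morris' theorem on the recurrence of wired trees \cite{Mo} enters that subject; see \cite{Ly03}, Section 7. The complement of $\F$ is a sparser set. Theorem \ref{main} implies that it is incomplete, and that every single tree of $\F$ supports a flow witnessing this.

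Ghosh \cite{Gh} proved completeness for rigid determinantal processes by reading a ratio of Gram determinants in two ways: as the squared distance from a kernel vector to the span of others, and as an intensity under a Palm measure. Negative association then controls that intensity. His argument involves no notion of density, and this is why it suits nonunimodular networks. We apply the same idea to the Palm measures of $\F$ at self-avoiding paths. The geometric reading shows that a long path is exponentially more likely to lie in $\F$ than in $\W$. The probabilistic reading, together with negative association, turns this gain into a flow on $\F$. Rigidity itself is not needed.

Two further tools are borrowed. Building a flow from a weighted count of paths is the second moment method of Lyons \cite{Ly89} and of Benjamini, Pemantle and Peres \cite{BPP}. To pass from one tree to all trees we use the Aldous--Broder algorithm. Dynamics of this kind were applied to infinite forests in \cite{HN} and \cite{Hu}, and Gwynne and Sung \cite{GS} have extended the algorithm to $\F$. We need only its finite version.

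Theorem \ref{number} follows from a separate estimate, in which a probability is again bounded by distances between kernel vectors. Write $x\con y$ if $x$ and $y$ lie in the same tree of $\F$, and let $R(x,y)$ be the free effective resistance.

\begin{theorem}
\label{twoarm}
In any network, for any vertices $x,x',y,y'$ with $x\ne y$,
\[ \P\big(x\con y,\ x'\con y',\ x\not\con x'\big)\le 2\,\frac{\sqrt{R(x,x')}+\sqrt{R(y,y')}}{\sqrt{R(x,y)}}. \]
\end{theorem}

\section{Definitions}
\label{defs}

This section describes the two forests and their kernels, lists the known results that we use, and fixes the language for flows on trees. A general reference is \cite{LP}.

The uniform spanning tree of a finite connected graph with conductances is the random spanning tree chosen with probability proportional to the product of its conductances. Let $G_n$ be finite connected induced subgraphs increasing to $G$, and let $\T_n$ be the uniform spanning tree of $G_n$. The free forest $\F$ is the weak limit of $\T_n$. The wired forest $\W$ is the weak limit obtained when all vertices outside $G_n$ are first identified to one vertex. All trees of both forests are infinite. We write $T_x$ for the tree of $\F$ containing $x$. Random walk always moves along an edge with probability proportional to its conductance.

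Orient each edge $e$ arbitrarily, from $e^-$ to $e^+$. For $f:V\to\R$ put
\[ \nabla f(e)=\sqrt{c(e)}\,\big(f(e^+)-f(e^-)\big),\qquad \en(f)=\sum_{e\in E}\nabla f(e)^2 . \]
Let $\HH_F\subset\ell^2(E)$ be the closed subspace of all $\nabla f$ with $\en(f)<\infty$. Let $\HH_W$ be the closure of the gradients of finitely supported functions. Then $\HH_D=\HH_F\ominus\HH_W$ consists of the gradients of harmonic functions of finite energy. Denote the orthogonal projections onto these spaces by $K_F$, $K_W$ and $K_D=K_F-K_W$. We use the following facts.

\begin{itemize}
\item[(F1)] The forests are determinantal (\cite{BP}; \cite{BLPS}, Section 7). That is, for finite $A\subset E$,
\[ \rho_F(A):=\P(A\subset\F)=\det K_F|_A,\qquad \rho_W(A):=\P(A\subset\W)=\det K_W|_A, \]
where $K|_A$ is the matrix $(K(e,e'))_{e,e'\in A}$.

\item[(F2)] The path from $x'$ to $x$ in $\T_n$ has the law of the loop erasure of random walk on $G_n$ started at $x'$ and stopped at $x$. If $G$ is transient, $\W$ can be sampled so as to contain the loop erasure of an infinite random walk from any given vertex (\cite{Wi}; \cite{BLPS}, Theorem 5.1).

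\item[(F3)] For random walk on $G_n$ from any starting vertex, the edges along which the other vertices are first entered form a tree with the law of $\T_n$ (\cite{Al}, \cite{Br}).

\item[(F4)] The tail $\sigma$-field of $\F$ is trivial. If $G$ is transitive, every automorphism-invariant event has probability $0$ or $1$ (\cite{BLPS}, Section 8).

\item[(F5)] On a transitive network, $\W$ has a.s.\ one tree or a.s.\ infinitely many (\cite{BLPS}, Section 9, together with \cite{LPS}; see also \cite{LP}, Chapter 10).
\end{itemize}

By (F1), $\delta(e)=K_D(e,e)=\|K_D(\cdot,e)\|^2$. Hence, for harmonic $h$ of finite energy,
\begin{equation}
\label{grad}
\nabla h(e)^2\le\delta(e)\,\en(h),
\end{equation}
with equality when $\nabla h$ is a multiple of $K_D(\cdot,e)$.

Fix $o\in V$, and let $k_x\in\HH_F$ be the vector for which $\langle\nabla f,k_x\rangle=f(x)-f(o)$ whenever $\en(f)<\infty$. The free effective resistance is
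\[ R(x,y)=\|k_x-k_y\|^2=\max\{|f(x)-f(y)|^2:\en(f)\le1\}. \]
It is the limit of the corresponding quantities $R_n(x,y)$ for $G_n$.

Now let $T$ be a locally finite tree with root $x$, and let $|v|$ be the distance from $x$ to $v$ in $T$. A \emph{flow of depth} $n\le\infty$ is a function $\theta\ge0$ on $\{v:|v|\le n\}$ such that, whenever $|v|<n$, $\theta(v)$ is the sum of $\theta$ over the children of $v$. It is a \emph{unit} flow if $\theta(x)=1$. For $\la>1$ set
\[ I_\la(\theta)=\sum_{|v|\le n}\la^{|v|}\theta(v)^2 . \]

\begin{definition}
A tree is \emph{$\la$-thick} if it has a unit flow $\theta$ of infinite depth with $I_\la(\theta)<\infty$. A vertex $v$ of a forest is a \emph{$\la$-fork} if deleting $v$ from its tree leaves at least three $\la$-thick components.
\end{definition}

Unit flows of infinite depth correspond to probability measures on the ends, $\theta(v)$ being the mass of the ends beyond $v$. Moving the root changes $\theta$ at finitely many vertices and changes $|v|$ by a bounded amount. So thickness does not depend on the root. We record three more properties.

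\begin{itemize}
\item[(T1)] A tree with a $\la$-thick subtree is $\la$-thick. If finitely many vertices are deleted from a $\la$-thick tree, some remaining component is $\la$-thick.

\item[(T2)] If a unit flow of infinite depth has $I_\la(\theta)<\la^m/2$, then there is a $\la$-fork within distance $m$ of the root.

\item[(T3)] If $\br(T)>\la$, then $T$ is $\la$-thick. If $T$ is $\la$-thick, then $\br(T)\ge\la$, and $T$ is transient and has uncountably many ends.
\end{itemize}

For the first half of (T1), put the root in the subtree and extend the flow by zero. For the second half, note that the subtree of descendants of any $v$ with $\theta(v)>0$ is $\la$-thick, and take such a $v$ deeper than all the deleted vertices.

In (T2), the values of $\theta$ at depth $m$ sum to $1$ and their squares sum to less than $1/2$. So at least three vertices of depth $m$ carry positive flow. The vertex at which the paths between these three meet is a $\la$-fork.

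The statements about $\br(T)$ in (T3) are Lyons' electrical characterisation of the branching number \cite{Ly90}. A flow with $I_\la(\theta)<\infty$ has finite energy in the usual sense, which gives transience. It also tends to $0$ at infinity, so the corresponding measure on the ends has no atoms.

\section{Branching of the free trees}
\label{branch}

Here we prove Theorem \ref{main}. We begin with two inequalities for Gram determinants, valid on every network. The first is classical and goes by the name of Koteljanskii.

\begin{proposition}
\label{gram}
For all finite sets $A,B\subset E$,
\begin{equation}
\label{na}
\rho_F(A\cup B)\,\rho_F(A\cap B)\le\rho_F(A)\,\rho_F(B)
\end{equation}
and
\begin{equation}
\label{gain}
\rho_W(A)\le\rho_F(A)\prod_{e\in A}\big(1-\delta(e)\big).
\end{equation}
\end{proposition}

\begin{proof}
The number $\rho_F(A)$ is the Gram determinant of the vectors $K_F(\cdot,a)$, $a\in A$. So if $\rho_F(A)>0$ and $e\notin A$, then
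\[ \P(e\in\F\mid A\subset\F)=\frac{\rho_F(A\cup\{e\})}{\rho_F(A)}
=\mathrm{dist}\big(K_F(\cdot,e),\ \mathrm{span}\{K_F(\cdot,a):a\in A\}\big)^2 . \]
This is the identity on which \cite{Gh} is built. Its right side can only decrease when $A$ grows.

To prove (\ref{na}) we may assume $\rho_F(A\cup B)>0$. Add the edges of $A\setminus B$ one at a time, first to $B$ and then, in the same order, to $A\cap B$. Comparing the two products of conditional intensities gives $\rho_F(A\cup B)/\rho_F(B)\le\rho_F(A)/\rho_F(A\cap B)$.

For (\ref{gain}), put $P=K_F|_A$ and $Q=K_D|_A$. Then $0\le Q\le P\le I$ and $K_W|_A=P-Q$. If $P$ is singular, so is $P-Q$, and there is nothing to prove. Otherwise
\[ \frac{\rho_W(A)}{\rho_F(A)}=\det(I-P^{-1}Q)=\det\big(I-Q^{1/2}P^{-1}Q^{1/2}\big). \]
The matrix $Q^{1/2}P^{-1}Q^{1/2}$ has the same eigenvalues as $P^{-1/2}QP^{-1/2}\le I$. It dominates $Q$, because $P^{-1}\ge I$. Therefore
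\[ 0\le I-Q^{1/2}P^{-1}Q^{1/2}\le I-Q, \]
and the ratio is at most $\det(I-Q)$. By Hadamard's inequality, this is at most the product of the diagonal entries $1-\delta(e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We identify a self-avoiding path $\eta$ with its set of edges, and write $|\eta|$ for its length. Proposition \ref{paths} below shows that $G$ is transient. Combined with (\ref{gain}), it also provides $\alpha\in(0,1)$ and $C_1<\infty$ such that
\begin{equation}
\label{expgain}
\rho_W(\eta)\le C_1\alpha^{|\eta|}\rho_F(\eta)
\end{equation}
for every finite self-avoiding path $\eta$. If $\delta\ge\delta_0$ on all edges, (\ref{gain}) gives this directly with $C_1=1$ and $\alpha=1-\delta_0$. We prove the theorem with $\beta_0=1/\alpha$. By (T3), it is enough to fix $\la\in(1,1/\alpha)$ and show that a.s.\ every tree is $\la$-thick.

Fix $x\in V$. For a self-avoiding path $\eta$ from $x$, let $\mu(\eta)$ be the probability that the loop erasure of an infinite random walk from $x$ begins with $\eta$. Let $\Gamma_n$ be the set of paths of length $n$ with $\mu(\eta)>0$. Then $\mu$ is a probability measure on each $\Gamma_n$, and these measures are consistent under taking initial segments. By (F2) and (\ref{expgain}),
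\begin{equation}
\label{mubound}
\mu(\eta)\le\rho_W(\eta)\le C_1\alpha^{|\eta|}\rho_F(\eta).
\end{equation}

Give each $\gamma\in\Gamma_n$ the random weight
\[ w(\gamma)=\frac{\mu(\gamma)}{\rho_F(\gamma)}\,\mathbf 1\{\gamma\subset\F\}. \]
For $v\in T_x$ with $|v|\le n$, let $\theta_n(v)$ be the total weight of the paths in $\Gamma_n$ that pass through $v$. Then $\theta_n$ is a flow of depth $n$ on $T_x$, and $\E[\theta_n(x)]=1$. Writing $\gamma\wedge\gamma'$ for the longest common initial segment of two paths, we have
\begin{equation}
\label{energy}
I_\la(\theta_n)=\sum_{\gamma,\gamma'\in\Gamma_n}w(\gamma)w(\gamma')\sum_{j=0}^{|\gamma\wedge\gamma'|}\la^j .
\end{equation}

If $\gamma$ and $\gamma'$ meet again after separating, their union contains a cycle, and $w(\gamma)w(\gamma')=0$. Otherwise their common edges are exactly those of $\gamma\wedge\gamma'$, and (\ref{na}) applies. In both cases
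\[ \E[w(\gamma)w(\gamma')]\le\frac{\mu(\gamma)\mu(\gamma')}{\rho_F(\gamma\wedge\gamma')}. \]
The sum of $\mu(\gamma)\mu(\gamma')$ over the pairs with $\gamma\wedge\gamma'=\eta$ is at most $\mu(\eta)^2$. Hence (\ref{energy}) and (\ref{mubound}) give
\begin{equation}
\label{moment}
\E[I_\la(\theta_n)]\le\sum_{m=0}^{n}\frac{\la^{m+1}}{\la-1}\sum_{\eta\in\Gamma_m}\frac{\mu(\eta)^2}{\rho_F(\eta)}
\le\frac{C_1\la}{\la-1}\sum_{m=0}^{\infty}(\la\alpha)^m=:M .
\end{equation}
The constant $M$ is finite and depends on neither $x$ nor $n$.

Next we let $n\to\infty$. Let $1/Y_n$ be the least value of $I_\la$ among unit flows of depth $n$ on $T_x$. Then $0<Y_n\le1$, and $Y_n$ decreases to a limit $Y$. By homogeneity, $\theta_n(x)^2\le Y_nI_\la(\theta_n)$. The Cauchy--Schwarz inequality and (\ref{moment}) yield
\[ 1=\big(\E[\theta_n(x)]\big)^2\le\E[Y_n]\,\E[I_\la(\theta_n)]\le M\,\E[Y_n]. \]
Thus $\E[Y]\ge1/M$. Since $Y\le1$, the event $\{Y\ge1/(2M)\}$ has probability at least $1/(2M)$.

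On this event $T_x$ has unit flows of every finite depth with $I_\la\le2M$. They take values in $[0,1]$, so a subsequence converges pointwise to a unit flow of infinite depth. By Fatou's lemma the limit also has $I_\la\le2M$.

Choose an integer $r_1$ with $\la^{r_1}>4M$. By (T2), for every $x$ the ball $B(x,r_1)$ contains a $\la$-fork of $\F$ with probability at least $1/(2M)$. Proposition \ref{alltrees} now shows that a.s.\ every tree of $\F$ is $\la$-thick.
\end{proof}

It remains to supply the two propositions quoted in this proof. The first says that a long path cannot avoid the edges on which the forests differ, although Definition \ref{unif} only places such edges near the path.

\begin{proposition}
\label{paths}
Under the hypotheses of Theorem \ref{main}, $G$ is transient. Moreover, there are $N\ge1$ and $\delta_1\in(0,1)$, depending only on $r$, $\delta_0$, $c_\pm$ and the maximal degree, such that every self-avoiding path of length $N$ contains an edge $e$ with $\delta(e)\ge\delta_1$. Consequently, every finite self-avoiding path $\eta$ satisfies
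\[ \prod_{e\in\eta}\big(1-\delta(e)\big)\le(1-\delta_1)^{\lfloor|\eta|/N\rfloor}. \]
\end{proposition}

\begin{proof}
We first obtain an isoperimetric inequality, by the edge count that is customarily used to identify the two forests on amenable graphs. Let $U\subset V$ be finite. Let $E(U)$ be the set of edges with both endpoints in $U$, and $\partial U$ the set of edges with exactly one.

The forest $\F$ has at most $|U|$ edges in $E(U)$. Since the trees of $\W$ are infinite, the forest $(U,\W\cap E(U))$ has at most $|\partial U|$ components, and so at least $|U|-|\partial U|$ edges. Taking expectations,
\begin{equation}
\label{count}
\sum_{e\in E(U)}\delta(e)\le|\partial U| .
\end{equation}

Let $b$ bound the number of vertices in a ball of radius $r$. At most $b|\partial U|$ vertices $x\in U$ have $B(x,r)\not\subset U$. For every other $x\in U$, the ball $B(x,r)$ contains an edge of $E(U)$ with $\delta\ge\delta_0$, and each edge lies in at most $b$ such balls. So (\ref{count}) gives $|U|\le b(1+1/\delta_0)|\partial U|$.

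By the discrete Cheeger inequality (\cite{Do}; \cite{LP}, Chapter 6), it follows that
\begin{equation}
\label{cheeger}
\sum_{v\in V}f(v)^2\le C_0\,\en(f)
\end{equation}
for all finitely supported $f$, with $C_0$ depending only on the stated parameters. In particular $G$ is transient. Passing to limits, every element of $\HH_W$ is the gradient of some $f\in\ell^2(V)$ which satisfies (\ref{cheeger}).

Now fix $x\in V$, and take an edge in $B(x,r)$ with $\delta\ge\delta_0$. The case of equality in (\ref{grad}) provides a harmonic function $h$ with $\en(h)=1$ and $h(x)=0$, such that
\[ |h(x')|\ge\tfrac12\sqrt{\delta_0/c_+} \]
at one endpoint $x'$ of that edge. We have $\en(|h|)\le1$. Projecting $\nabla|h|$ onto $\HH_D$ and $\HH_W$, we write
\[ |h|=u+f, \]
where $u$ is harmonic, $\en(u)\le1$ and $\sum_v f(v)^2\le C_0$.

The function $f=|h|-u$ is subharmonic and vanishes at infinity, so $f\le0$ by the maximum principle. Thus $u\ge|h|\ge0$. Let $p_*>0$ be a lower bound for the transition probabilities between neighbours. Since $u$ is harmonic and non-negative,
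\[ u(x)\ge p_*^{\,r}u(x')\ge\tfrac12\,p_*^{\,r}\sqrt{\delta_0/c_+}=:3a . \]

Choose an integer $N>C_0/a^2$. Fewer than $N$ vertices have $|f|\ge a$. So any self-avoiding path of length $N$ from $x$ contains a vertex $y$ with $u(y)-|h(y)|<a$. For this $y$,
\[ |u(x)-u(y)|+|h(x)-h(y)|\ge u(x)-u(y)+|h(y)|>2a . \]
Hence one of $u$ and $h$ changes by more than $a/N$ across some edge $e$ of the path. Both functions are harmonic with energy at most $1$, so (\ref{grad}) gives $\delta(e)\ge c_-a^2/N^2=:\delta_1$. The last assertion follows by cutting $\eta$ into segments of length $N$.
\end{proof}

\begin{remark}
On the $d$-regular tree, $d\ge3$, we have $\F=E$ and $\delta\equiv1-2/d$. Theorem \ref{main} gives $\br\ge d/2$, and the true value is $d-1$.
\end{remark}

\section{From one tree to all trees}
\label{all}

In this section we upgrade positive probability to probability one. This finishes the proof of Theorem \ref{main} and leads to Theorem \ref{ends}. Throughout, $\la>1$ is fixed, and we say ``thick'' and ``fork'' for $\la$-thick and $\la$-fork.

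\begin{proposition}
\label{alltrees}
Let $G$ be a transient network of bounded geometry. Suppose there are $r_1<\infty$ and $q>0$ such that every ball of radius $r_1$ contains a fork of $\F$ with probability at least $q$. Then a.s.\ every tree of $\F$ is thick.
\end{proposition}

\begin{proof}
Fix $o\in V$. Let $(X_t)$ be a random walk from $o$, and let $\F'$ be a free forest independent of it. Put $S_m=\{X_0,\dots,X_m\}$ and $S=\bigcup_mS_m$. We first show that a.s.\ $S$ contains a fork of $\F'$.

Let $b_1$ bound the number of vertices in a ball of radius $r_1$. Let $V_0$ be the deterministic set of vertices which are forks with probability at least $q/b_1$. Every vertex is within distance $r_1$ of $V_0$, and the transition probabilities are bounded below. So the walk a.s.\ visits $V_0$ infinitely often. By transience, $S\cap V_0$ is a.s.\ infinite.

Condition on the walk, and let $\mathcal A$ be the event that $S$ contains infinitely many forks of $\F'$. By Fatou's lemma, $\mathcal A$ has conditional probability at least $q/b_1$. Two forests which differ in finitely many edges have the same forks up to a finite set; this follows by comparing each with their intersection and using Proposition \ref{stable} below. So $\mathcal A$ coincides, on forests, with a tail event. By (F4) its conditional probability is $1$. Therefore
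\begin{equation}
\label{hit}
\P(S_m\text{ contains a fork of }\F')\to1\qquad\text{as }m\to\infty .
\end{equation}

Now fix $m$, and use the coupling of Proposition \ref{coupling} below. Suppose that $v\in S_m$ is a fork of $\F'$. At most one edge at $v$ is directed away from $v$. Hence one of the thick components left by deleting $v$, call it $L$, is attached to $v$ by an edge directed towards $v$. Each vertex has at most one outgoing edge, so induction on the distance from $v$ shows that all edges of $L$ are directed towards $v$.

By (T1), some component $L'$ of $L\setminus S_m$ is thick. The outgoing edge of the vertex of $L'$ nearest to $v$ ends in $S_m$. This edge, and all edges of $L'$, are outgoing edges of vertices outside $S_m$, so they belong to $\F$. Since $S_m\subset T_o$, the tree $T_o$ contains $L'$, and it is thick by (T1).

We have shown that $\P(T_o\text{ is thick})$ is at least the probability in (\ref{hit}), for every $m$. So it equals $1$. As $o$ was arbitrary and $V$ is countable, the proposition follows.
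\end{proof}

\begin{proposition}
\label{stable}
Deleting one edge from a locally finite forest creates no forks and destroys at most two.
\end{proposition}

\begin{proof}
No fork is created, by (T1). Let $T$ be one of the two trees produced by the deletion, rooted at its endpoint of the deleted edge. Let $v\ne v'$ be vertices of $T$ which were forks before the deletion. It suffices to show that one of them is still a fork.

Each of $v$ and $v'$ has at least two children whose subtrees of descendants are thick. Exchanging the names if necessary, assume that $v'$ is not a descendant of $v$. One of the two thick subtrees below $v'$ does not contain $v$. That subtree lies in the component of $T\setminus\{v\}$ containing the parent of $v$, so this component is thick. Together with the two thick subtrees below $v$, it makes $v$ a fork of $T$.
\end{proof}

\begin{proposition}
\label{coupling}
Let $G$ be any network, $o\in V$ and $m\ge0$. There is a coupling of a random walk $X_0=o,X_1,\dots,X_m$, two free forests $\F$ and $\F'$, and an orientation of the edges of $\F'$, such that:
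\begin{itemize}
\item[(i)] $\F'$, regarded as an unoriented forest, is independent of the walk;
\item[(ii)] the set $S_m=\{X_0,\dots,X_m\}$ induces a connected subgraph of $\F$;
\item[(iii)] every vertex has at most one outgoing edge in $\F'$, and the outgoing edges of vertices outside $S_m$ belong to $\F$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $n$ so large that $G_n$ contains $B(o,m+1)$, and run a random walk $(X_t)_{t\ge0}$ on $G_n$ from $o$. Its first $m$ steps have the law of the walk on $G$. Let $\T_n$ be the tree of first entrance edges of $(X_t)_{t\ge0}$, and let $\T_n'$ be that of $(X_t)_{t\ge m}$. In $\T_n'$, direct the edge through which $v$ is first entered away from $v$.

By (F3) and the Markov property, both trees are uniform spanning trees of $G_n$, and the unoriented tree $\T_n'$ is independent of $X_0,\dots,X_m$. The first entrance edges used up to time $m$ form a spanning tree of $S_m$ inside $\T_n$. A vertex outside $S_m$ has the same first entrance edge for both walks. So (i), (ii) and (iii) hold for $\T_n$ and $\T_n'$.

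The first $m$ steps, the two edge sets and the orientation take values in a compact product space, in which (ii) and (iii) are closed conditions. Independence is preserved by weak limits. Any subsequential limit of the joint laws as $n\to\infty$ is therefore a coupling of the required kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
A transitive network has bounded geometry. Some edge $e$ has $\delta(e)>0$, and every vertex is incident to an image of $e$ under an automorphism. So the forests are uniformly distinct, $G$ is transient by Proposition \ref{paths}, and Theorem \ref{main} applies. Thus the essential supremum $\beta$ of $\br(T_o)$ exceeds $1$. It is finite because the degrees are bounded, and it does not depend on $o$.

Let $1<\la<\beta$. By (T3) and (T2), $T_o$ contains a $\la$-fork with positive probability. So some vertex is a $\la$-fork with positive probability, and by transitivity this probability is the same for all vertices. Proposition \ref{alltrees} and (T3) show that a.s.\ every tree has branching number at least $\la$. Letting $\la\uparrow\beta$ along a sequence, we find that a.s.\ every tree has branching number $\beta$. The remaining assertions follow from (T3).
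\end{proof}

\section{The number of trees}

We now turn to Question \ref{qnum}. We first deduce Theorem \ref{number} from Theorem \ref{twoarm}, and then prove the latter.

\begin{proof}[Proof of Theorem \ref{number}]
By (F4), the number of trees of $\F$ is a.s.\ a constant $k$. Suppose that $2\le k<\infty$. We will show that $R$ is bounded, and then that $\delta\equiv0$.

Choose $\ell$ such that $B(o,\ell)$ meets all $k$ trees with probability at least $3/4$, and put
\[ s=\max\{\sqrt{R(o,x)}:x\in B(o,\ell)\}. \]
Let $u,v$ be vertices with $\sqrt{R(u,v)}>2s$. By transitivity, with probability at least $1/2$ both $B(u,\ell)$ and $B(v,\ell)$ meet all the trees. In that case there are $x,x'\in B(u,\ell)$ and $y,y'\in B(v,\ell)$ with $x\con y$, $x'\con y'$ and $x\not\con x'$. Since $\sqrt R$ is a metric, Theorem \ref{twoarm} and a union bound give
\[ \frac12\le|B(o,\ell)|^4\,\frac{8s}{\sqrt{R(u,v)}-2s}. \]
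Hence $\sup_{u,v}R(u,v)<\infty$.

Consider the standard harmonic embedding $\Phi:V\to\HH_D$ given by $\Phi(x)=K_Dk_x$. It is bounded, because $\|\Phi(x)\|^2\le R(o,x)$. It is harmonic, because $\langle\Phi(x),\nabla h\rangle=h(x)-h(o)$ for every harmonic $h$ of finite energy. For an edge $e$ we have $\sqrt{c(e)}\,(k_{e^+}-k_{e^-})=K_F(\cdot,e)$, and therefore
\[ c(e)\,\|\Phi(e^+)-\Phi(e^-)\|^2=\delta(e). \]

For a random walk $(X_t)$ from $o$, the process $\Phi(X_t)$ is thus a bounded martingale in $\HH_D$ started at $0$. Its increments are orthogonal, so by transitivity
\[ \E\|\Phi(X_t)\|^2=t\,\frac{\sum_{e\ni o}\delta(e)}{\sum_{e\ni o}c(e)} . \]
The left side is bounded in $t$. It follows that $\delta$ vanishes on the edges at $o$, and hence everywhere. So $\F$ has the law of $\W$, and $2\le k<\infty$ contradicts (F5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{twoarm}]
Let $\mathcal O$ be the set of spanning subgraphs of $G$ which contain two vertex-disjoint paths, one from $x$ to $y$ and one from $x'$ to $y'$. Paths of length zero are allowed. The event in the theorem implies $\F\in\mathcal O$. Since $\mathcal O$ is open in the product topology,
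\begin{equation}
\label{port}
\P(\F\in\mathcal O)\le\liminf_{n\to\infty}\P(\T_n\in\mathcal O).
\end{equation}

Let $G_n$ contain the four vertices. Write $[a,b]$ for the path from $a$ to $b$ in $\T_n$, and $\en_n$ for the energy in $G_n$. If $\T_n\in\mathcal O$, then $[x,y]$ and $[x',y']$ are disjoint. In a tree, all paths between two disjoint subtrees contain the shortest such path. So $[x,x']$ and $[y,y']$ have a vertex in common.

Choose $f$ on $G_n$ with $f(x)=0$, $f(y)=1$ and $\en_n(f)=1/R_n(x,y)$. Considering the value of $f$ at a common vertex, we get
\begin{equation}
\label{split}
\P(\T_n\in\mathcal O)\le\P\big([x,x']\text{ meets }\{f\ge\tfrac12\}\big)+\P\big([y,y']\text{ meets }\{f\le\tfrac12\}\big).
\end{equation}

Let $g(z)$ be the probability that random walk on $G_n$ from $z$ hits $\{f\ge\frac12\}$ before $x$. By (F2), the first term on the right of (\ref{split}) is at most $g(x')$. The function $g$ has the least energy among functions equal to $0$ at $x$ and to $1$ on $\{f\ge\frac12\}$. Comparison with $\min(2f,1)$ gives $\en_n(g)\le4/R_n(x,y)$. Hence
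\[ g(x')=g(x')-g(x)\le\sqrt{R_n(x,x')\,\en_n(g)}\le2\sqrt{\frac{R_n(x,x')}{R_n(x,y)}} . \]
The same argument, applied to $1-f$, bounds the second term by $2\sqrt{R_n(y,y')/R_n(x,y)}$. Since $R_n\to R$, the theorem follows from (\ref{port}).
\end{proof}

\section{Rough isometries}

A map between graphs is a \emph{rough isometry} if it distorts distances by at most a multiplicative and an additive constant, and every vertex of the target is within bounded distance of its image. We prove Corollary \ref{rough} by localising Soardi's argument \cite{So} that such maps preserve the existence of non-constant harmonic functions of finite energy.

\begin{proof}[Proof of Corollary \ref{rough}]
By Theorem \ref{main}, it suffices to show that the forests of $G$ are uniformly distinct. Let $G'=(V',E',c')$ be the transitive network, and mark its projections with a prime. Let $\phi:V\to V'$ be a rough isometry. Choose a rough isometry $\psi:V'\to V$ such that $\phi\circ\psi$ is within bounded distance of the identity. Below, $C$ is a sufficiently large constant depending only on these data.

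Let $g$ have finite energy on $G'$. The increment of $g\circ\phi$ across an edge $e$ is a sum of boundedly many increments of $g$, across edges within bounded distance of $\phi(e^-)$. Each edge of $G'$ is used for boundedly many $e$. So composition with $\phi$ increases energy by at most a constant factor, and it preserves finiteness of the support. The same holds for $\psi$.

In the same way, $g\circ\phi\circ\psi-g\in\ell^2(V')$, so the gradient of this function lies in $\HH_W'$. On either network, $\|K_D\nabla f\|^2$ is the infimum of $\en(f-f_0)$ over finitely supported $f_0$. Consequently
\begin{equation}
\label{pull}
\|K_D'\nabla g\|=\|K_D'\nabla(g\circ\phi\circ\psi)\|\le C\,\|K_D\nabla(g\circ\phi)\| .
\end{equation}

Fix $o'\in V'$ and a harmonic function $h$ on $G'$ with energy $1$. Given $x\in V$, let $\sigma$ be an automorphism of $G'$ taking $\phi(x)$ to $o'$, and put $\xi=\nabla(h\circ\sigma\circ\phi)$. Then $\|\xi\|\le C$, and $\|K_D\xi\|\ge1/C$ by (\ref{pull}).

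The energy of $h$ outside a large ball about $o'$ is small. By the local estimate on increments above, there is therefore an $r$, independent of $x$, such that the restriction of $\xi$ to the edges outside $E_x:=E(B(x,r))$ has norm at most $1/(2C)$. It follows that
\[ \frac1{2C}\le\|K_D(\xi\mathbf 1_{E_x})\|\le\sum_{e\in E_x}|\xi(e)|\sqrt{\delta(e)}\le C\Big(\sum_{e\in E_x}\delta(e)\Big)^{1/2}. \]
The number of edges in $E_x$ is bounded uniformly in $x$. So $E_x$ contains an edge on which $\delta$ is at least a fixed positive constant, as Definition \ref{unif} requires.
\end{proof}

\begin{thebibliography}{BLPS}

\bibitem[Al]{Al} D. Aldous, The random walk construction of uniform spanning trees and uniform labelled trees, \emph{SIAM J. Discrete Math.} 3 (1990).

\bibitem[BLPS]{BLPS} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Uniform spanning forests, \emph{Ann. Probab.} 29 (2001), 1--65.

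\bibitem[BPP]{BPP} I. Benjamini, R. Pemantle, Y. Peres, Unpredictable paths and percolation, \emph{Ann. Probab.} 26 (1998).

\bibitem[Br]{Br} A. Broder, Generating random spanning trees, \emph{Proc. 30th IEEE Symposium on Foundations of Computer Science} (1989).

\bibitem[BP]{BP} R. Burton, R. Pemantle, Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances, \emph{Ann. Probab.} 21 (1993).

\bibitem[Do]{Do} J. Dodziuk, Difference equations, isoperimetric inequality and transience of certain random walks, \emph{Trans. Amer. Math. Soc.} 284 (1984).

\bibitem[Gh]{Gh} S. Ghosh, Determinantal processes and completeness of random exponentials: the critical case, \emph{Probab. Theory Related Fields} 163 (2015).

\bibitem[GS]{GS} E. Gwynne, J. Sung, Random walk reflected off of infinity, with applications to uniform spanning forests and supercritical Liouville quantum gravity, arXiv:2506.18827.

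\bibitem[Hu]{Hu} T. Hutchcroft, Interlacements and the wired uniform spanning forest, \emph{Ann. Probab.} 46 (2018).

\bibitem[HN]{HN} T. Hutchcroft, A. Nachmias, Indistinguishability of trees in uniform spanning forests, \emph{Probab. Theory Related Fields} 168 (2017).

\bibitem[LY]{LY} X. Li, Y. Yu, A zero-one law for swap-invariant events in uniform spanning forests, arXiv:2610.00938.

\bibitem[Ly89]{Ly89} R. Lyons, The Ising model and percolation on trees and tree-like graphs, \emph{Comm. Math. Phys.} 125 (1989).

\bibitem[Ly90]{Ly90} R. Lyons, Random walks and percolation on trees, \emph{Ann. Probab.} 18 (1990).

\bibitem[Ly03]{Ly03} R. Lyons, Determinantal probability measures, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 98 (2003).

\bibitem[LMS]{LMS} R. Lyons, B. Morris, O. Schramm, Ends in uniform spanning forests, \emph{Electron. J. Probab.} 13 (2008), 1702--1725.

\bibitem[LP]{LP} R. Lyons, Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

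\bibitem[LPS]{LPS} R. Lyons, Y. Peres, O. Schramm, Markov chain intersections and the loop-erased walk, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).

\bibitem[Mo]{Mo} B. Morris, The components of the wired spanning forest are recurrent, \emph{Probab. Theory Related Fields} 125 (2003).

\bibitem[PT]{PT} G. Pete, \'A. Tim\'ar, The free uniform spanning forest is disconnected in some virtually free groups, depending on the generator set, \emph{Ann. Probab.} 50 (2022).

\bibitem[So]{So} P. M. Soardi, Rough isometries and Dirichlet finite harmonic functions on graphs, \emph{Proc. Amer. Math. Soc.} 119 (1993).

\bibitem[Ta]{Ta} P. Tang, Weights of uniform spanning forests on nonunimodular transitive graphs, \emph{Electron. J. Probab.} 26 (2021).

\bibitem[Ti]{Ti} \'A. Tim\'ar, Indistinguishability of the components of random spanning forests, \emph{Ann. Probab.} 46 (2018).

\bibitem[Wi]{Wi} D. B. Wilson, Generating random spanning trees more quickly than the cover time, \emph{Proc. 28th ACM Symposium on the Theory of Computing} (1996).

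\end{thebibliography}

\end{document}
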